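\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\providecommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\umu}{\underline{\mu}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\title{A global compactness theorem for\\ four-dimensional Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that complete four-dimensional gradient Ricci shrinkers with entropy bounded below subconverge to an orbifold shrinker, smoothly away from a finite set whose cardinality is bounded in terms of the entropy. Previously this set was only known to be locally finite. The result follows from a global curvature estimate, which also shows that every four-dimensional shrinker satisfies $\abs{\Rm}\leq CR$, with no assumption on the scalar curvature. The proof counts points of low Nash entropy on a spacetime level set of the potential.
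\end{abstract}

\section{Introduction}

A \emph{gradient shrinker} is a complete connected Riemannian manifold $(M^n,g)$ together with a function $f$ such that
\begin{equation}
\Rc+\D^2f=\tfrac12 g.
\end{equation}
Shrinkers model the singularities of the Ricci flow. They are classified only up to dimension three, and in higher dimensions one tries to understand how they can degenerate. Haslhofer and M\"uller \cite{HM11} proved that a lower entropy bound and local $L^{n/2}$ bounds for $\Rm$ imply subconvergence to an orbifold shrinker in the \emph{pointed orbifold Cheeger-Gromov sense}. This means pointed Gromov-Hausdorff convergence, together with smooth convergence of the metrics and potentials away from a locally finite set of points. For $n=4$, they derived the energy bounds from a bound on the Euler characteristic and the assumption that $\abs{\D f}\geq c>0$ outside a fixed ball.

Later they removed these two assumptions \cite{HM15}, using the work of Cheeger-Naber \cite{CN15}. Li-Li-Wang \cite{LLW21} and Huang-Li-Wang \cite{HLW21} showed that in every dimension the entropy bound alone gives a limit with singularities of codimension four. Buzano-Yudowitz \cite{BY23} constructed the bubble tree at each orbifold point and proved a local energy identity. All these results are local. They control the degeneration in a ball around the basepoint, with constants that depend on its radius. Even for $n=4$, they allow a limit with infinitely many singular points, at which an infinite amount of energy is lost.

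There is a parallel difficulty for a single four-dimensional shrinker. Munteanu-Wang \cite{MW15} proved that $\abs{\Rm}\leq CR$ if the scalar curvature $R$ is bounded, and Cao-Ribeiro-Zhou \cite{CRZ21} obtained curvature bounds under a restriction on the growth of $R$. Chow-Freedman-Shin-Zhang \cite{CFSZ20} showed that $\abs{\Rm}$ grows at most quadratically if the shrinker is a blow-up limit of a closed Ricci flow. For general shrinkers, these results leave open whether ever sharper Ricci-flat bubbles can occur along a sequence of points going to infinity. Li-Zhang recently bounded $R$ on K\"ahler shrinkers \cite{LZ26b}, but in their work on real dimension four \cite{LZ26a} such a bound is an assumption.

In this article we resolve both difficulties. We normalize the potential and define the entropy by
\begin{equation}\label{1.norm}
R+\abs{\D f}^2=f,\qquad \mu(g)=\log\int_M(4\pi)^{-n/2}e^{-f}dV.
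\end{equation}
This is the entropy of \cite{HM11}, where the potential is $f+\mu(g)$. The basepoint $p$ is a minimum point of $f$. Our main results are the following.

\begin{thm}\label{1.main1}
For every $\umu>-\infty$ there are $N,E<\infty$ with the following property. Let $(M_i^4,g_i,f_i,p_i)$ be gradient shrinkers with $\mu(g_i)\geq\umu$. Then a subsequence converges to an orbifold gradient shrinker $M_\infty$ in the pointed orbifold Cheeger-Gromov sense, and both the limit and the convergence are smooth outside a set $S\subset M_\infty$ with
\begin{equation}\label{1.count}
\#S\leq N,\qquad \sum_{q\in S}\,\lim_{r\to0}\limsup_{i\to\infty}\int_{B_r(q_i)}\abs{\Rm_{g_i}}^2dV_{g_i}\leq E.
\end{equation}
Here $q_i\in M_i$ are points converging to $q$.
\end{thm}

\begin{thm}\label{1.main2}
For every $\umu>-\infty$ there are $N,C_0,C_1,\ldots<\infty$ such that every gradient shrinker $(M^4,g,f)$ with $\mu(g)\geq\umu$ contains a nonempty set $Q$ of at most $N$ points with
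\begin{equation}\label{1.est}
\abs{\D^k\Rm}(x)\leq C_k\big(R(x)+d(x,Q)^{-2}\big)^{1+k/2}
\end{equation}
for all $x\in M\setminus Q$ and all $k\geq0$.
\end{thm}

Every shrinker has finite entropy, so the next statement needs no hypotheses.

\begin{cor}\label{1.cor}
On every four-dimensional gradient shrinker there are constants $A_k<\infty$ such that $\abs{\D^k\Rm}\leq A_kR^{1+k/2}$. In particular $\abs{\Rm}\leq A_0R$, and the curvature grows at most quadratically.
\end{cor}

\begin{rem}
K\"ahler-Einstein del Pezzo surfaces of degree four all have the same entropy, and they can degenerate to orbifolds \cite{OSS16}. Hence the term $d(x,Q)^{-2}$ cannot be dropped, and $A_0$ cannot be bounded in terms of the entropy. Their products with $\RR^{n-4}$ show that both theorems fail for $n\geq5$. We do not prove that $R$ is bounded, nor that $Q$ stays within a uniform distance of $p$.
\end{rem}

The idea is as follows. Near a point $x$, elliptic theory gives uniform estimates at the scale $\ell(x)=(1+f(x))^{-1/2}$. We have to show that only boundedly many balls of this size contain a bubble. To compare balls at very different distances from $p$, we use the self-similar Ricci flow and look at $x$ at the time $-1/f(x)$. This maps the whole exterior region of $M$ onto a spacetime hypersurface of \emph{bounded} parabolic diameter. At intermediate scales, the flow almost splits a line transverse to this hypersurface. A bubble forces the Nash entropy below that of $S^2\times\RR^2$, so for orientable $M$ the only self-similar models that it can see are $(S^3/\Gamma)\times\RR$ and $(S^2\times_{\ZZ_2}\RR)\times\RR$. In each of them the hypersurface contains only one location of such low entropy. Thus bubbles can separate only at scales where the entropy drops, and there are boundedly many such scales.

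We rely on Bamler's theory \cite{Bam20a,Bam20c}, as extended to shrinkers by Li-Wang \cite{LW20,LW24}. Counting the scales where a monotone quantity drops is the principle of quantitative stratification \cite{CN13}. Using the potential to split off a line is also a familiar idea; the closest instances are \cite{BCDMZ22} for steady solitons and \cite{BB25} for shrinkers at points with a Type~I scalar curvature bound. The main new steps are Lemma \ref{3.annulus} and Proposition \ref{3.cover}.

Section \ref{S2} collects the estimates we need, with the proofs of its lemmas deferred to Appendix \ref{SA}. Section \ref{S3} contains the counting argument, and in Section \ref{S4} we deduce the results stated above.

\section{Some estimates for shrinkers and their Ricci flows}\label{S2}

\emph{Throughout, shrinkers are four-dimensional, are normalized by (\ref{1.norm}), and satisfy $\mu(g)\geq\umu$. Constants depend only on $\umu$ and on the indicated parameters.}

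\medskip
We have $R\geq0$ and $d(x,p)-20\leq2\sqrt{f(x)}\leq d(x,p)+\sqrt8$, see \cite[Sec.~2]{HM11}. Hence $\ell=(1+f)^{-1/2}$ satisfies
\begin{equation}\label{2.ell}
R+\abs{\D f}^2\leq\ell^{-2},\qquad \abs{\D\ell^{-1}}\leq\tfrac12,\qquad d(\cdot,p)\leq22\,\ell^{-1}.
\end{equation}
It follows that $\abs{f-f(x)}\leq C(L)$ on $B_{L\ell(x)}(x)$, so $\ell$ is comparable to $\ell(x)$ on this ball. By \cite[Thm.~1.2]{LW24}, every ball satisfies
\begin{equation}\label{2.vol}
\Vol B_r(x)\leq Cr^4,\qquad\text{and}\qquad \Vol B_r(x)\geq cr^4\ \text{ if }R\leq r^{-2}\text{ on }B_r(x).
\end{equation}
The first lemma records the known local theory in a form that is uniform in $x$.

\begin{lemma}[Estimates at the scale $\ell$]\label{2.local}
Let $x\in M$ and $\ell=\ell(x)$.
\begin{enumerate}
\item[(a)] We have $\int_{B_{2\ell}(x)}\abs{\Rm}^2dV\leq C$.
\item[(b)] There is a nonempty set $Q_x\subset M$ of at most $C$ points such that $\abs{\Rm}\leq C(\ell^{-2}+d(\cdot,Q_x)^{-2})$ on $B_\ell(x)$.
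\item[(c)] If $r\leq\ell$ and $\abs{\Rm}\leq Lr^{-2}$ on $B_r(x)$, then $\abs{\D^k\Rm}(x)\leq C(k,L)r^{-2-k}$.
\end{enumerate}
\end{lemma}

Let $\phi_t$, $t<0$, be the diffeomorphisms generated by $\abs{t}^{-1}\D f$ with $\phi_{-1}=\mathrm{id}$. Then $g_t=\abs t\phi_t^*g$ is a Ricci flow. With $\Box=\partial_t-\Delta_{g_t}$, the function $F=\abs t f\circ\phi_t$ satisfies
\begin{equation}\label{2.F}
\abs{\D F}^2=F-t^2R,\quad \D^2F=\tfrac12g_t-\abs t\Rc,\quad \partial_tF=-\abs tR,\quad \Box F=-2.
\end{equation}
Let $K$ be the heat kernel of the flow. For $z=(x,t)$ and $s=t-\tau<t$, the conjugate heat kernel measure and the pointed Nash entropy are
\[
d\nu_{z;s}=K(z;\cdot,s)\,dV_s,\qquad \sN_z(\tau)=-\int_M\log\big((4\pi\tau)^2K(z;\cdot,s)\big)d\nu_{z;s}-2.
\]
For $x\in M$ we abbreviate $\sN_x=\sN_{(x,-1)}$. The following facts are proved in \cite{LW20,LW24} without curvature assumptions. They are invariant under parabolic rescaling.
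\begin{enumerate}
\item[(K1)] $K$ has the semigroup property and represents all bounded solutions of the heat equation. Each $\nu_{z;s}$ is a probability measure, $\int K(x,t;y,s)\,dV_t(x)\leq1$, and $K\leq e^{-\umu}(4\pi\tau)^{-2}$.
\item[(K2)] The $1$-Wasserstein distance $d_W^s(\nu_{z;s},\nu_{z';s})$ with respect to $g_s$ is nondecreasing in $s$. The variance satisfies $\iint d_s^2\,d\nu_{z;s}d\nu_{z;s}\leq H\tau$, where $H=\frac32\pi^2+4$. In particular there is a \emph{center} $y$ with $\int d_s^2(y,\cdot)\,d\nu_{z;s}\leq H\tau$.
\item[(K3)] $\sN_z(\tau)$ is nonincreasing in $\tau$ and takes values in $[\umu,0]$.
\item[(K4)] There is $\eps_0>0$ such that $\sN_z(r^2)\geq-\eps_0$ implies $\abs{\D^k\Rm}(z)\leq C(k)r^{-2-k}$. This is \cite[Thm.~1.5]{LW24} combined with Shi's estimates.
\end{enumerate}
If $G\geq0$ is locally Lipschitz and $\Box G\geq0$ weakly on $M\times[s,t]$, then
\begin{equation}\label{2.super}
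\int_MG(\cdot,s)\,d\nu_{z;s}\leq G(z).
\end{equation}
Indeed, take compactly supported initial data between $0$ and $G(\cdot,s)$. The Dirichlet solutions on an exhaustion of $M$ stay below $G$ and increase to the bounded solution, which is represented by $K$.

Given a sequence of shrinkers, spacetime points $z_i=(x_i,t_i)$ and scales $r_i>0$, we call $(z_i,r_i)$ \emph{almost self-similar} if $\sN_{z_i}(\tau r_i^2)$ converges to the same number $\mu_\infty$ for every $\tau>0$. The next result is Bamler's description of limits with constant Nash entropy \cite[Sec.~2]{Bam20c}, in dimension four. Li-Wang \cite[Sec.~6]{LW24} extended the theory of \cite{Bam20c} to shifted and rescaled flows of shrinkers without curvature bounds; see also \cite{BB25,LZ26b} for its use in this setting.

\begin{thm}[Self-similar limits; Bamler, Li-Wang]\label{2.limit}
Let $(z_i,r_i)$ be almost self-similar. After passing to a subsequence, there is a complete connected orbifold shrinker $(X,h,f_X)$ with isolated singularities and entropy $\mu_\infty$ such that the following holds. The flows $r_i^{-2}g_{i,t_i+r_i^2s}$ converge locally smoothly, via time-preserving embeddings, to the Ricci flow $h_s$ of $X$ on $X_{\mathrm{reg}}\times(-\infty,0)$. The rescaled conjugate heat kernels based at $z_i$ converge locally smoothly to the probability densities
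\[
v_X=(4\pi\abs s)^{-2}\exp(-f_X\circ\phi_s-\mu_\infty).
\]
\end{thm}

We will use this together with two observations. We write $a_i\ll b_i$ if $a_i/b_i\to0$.
\begin{enumerate}
\item[(O1)] For any $z_i$ and $0<a_i\ll b_i$, there are $a_i\ll r_i\ll b_i$ such that a subsequence of $(z_i,r_i)$ is almost self-similar. To see this, cut $[\log a_i,\log b_i]$ into equal intervals whose number and length both tend to infinity. By (K3), we can take for $\log r_i$ the midpoint of an interval with the least entropy drop.
\item[(O2)] If $r_i^2R(z_i)\to0$ in Theorem \ref{2.limit}, then $X=\RR^4/\Gamma$ and $\mu_\infty=-\log\abs\Gamma$. Indeed, since $\Box R=2\abs{\Rc}^2$, inequality (\ref{2.super}) shows that the limit is scalar-flat, hence Ricci-flat. Then $\D^2f_X=h/2$, so $X$ is isometric to its tangent cone at the minimum of $f_X$.
\end{enumerate}

We now introduce the hypersurface mentioned in the introduction. To $x\in M$ with $f(x)\geq1$ we attach the spacetime point
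\[
\hat x=(\phi_t^{-1}(x),t),\qquad t=-1/f(x).
\]
By self-similarity,
\begin{equation}\label{2.hat}
F(\hat x)=1,\qquad R(\hat x)=f(x)R(x),\qquad \sN_{\hat x}\big(\tau/f(x)\big)=\sN_x(\tau).
\end{equation}

\begin{lemma}[Second moment of the potential]\label{2.moment}
If $z=(x,t)$ satisfies $F(z)=1$, then for all $\tau>0$
\[
\int_M(F-1-2\tau)^2\,d\nu_{z;t-\tau}\leq2\tau(1+2\tau).
\]
\end{lemma}

For spacetime points $z,z'$ at times $t,t'$, call $r>0$ \emph{admissible} if
\[
\abs{t-t'}\leq r^2\qquad\text{and}\qquad d_W^s(\nu_{z;s},\nu_{z';s})\leq r\ \text{ at }s=\min\{t,t'\}-r^2.
\]
Let $D(z,z')$ be the infimum of the admissible numbers. By (K2), $D$ is finite and every $r>D(z,z')$ is admissible. This is a variant of Bamler's $P^*$-neighborhoods \cite{Bam20a} and of the spacetime distance of Fang-Li \cite{FL25}.

\begin{lemma}[Doubling]\label{2.doubling}
$D$ is a pseudometric. There is $m<\infty$ such that every set of $D$-diameter $r\in(0,\infty)$ is a union of at most $m$ sets of $D$-diameter at most $r/8$.
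\end{lemma}

\begin{lemma}[Comparison of distances]\label{2.compare}
Let $f(x),f(y)\geq1$. Then $D(\hat x,\hat y)\leq100$. If moreover $A\geq1$, $f(x)\geq8A^2$ and $D(\hat x,\hat y)\leq A/f(x)$, then $d(x,y)\leq C(A)\ell(x)$.
\end{lemma}

\section{An entropy counting argument}\label{S3}

\emph{In this section all shrinkers are orientable.} Our goal is to cover the set
\[
\sB=\big\{x\in M:\ \sN_x(\ell(x)^2)\leq\log\tfrac23\big\}
\]
by a bounded number of balls $B_{\ell(x)}(x)$. The threshold is chosen to lie strictly between the entropy $\log\frac12$ of $\RR^4/\ZZ_2$ and the entropy $\log\frac2e$ of $S^2\times\RR^2$. We write $S^2\times_{\ZZ_2}\RR$ for the quotient of $S^2\times\RR$ by $(\theta,w)\mapsto(-\theta,-w)$.

\begin{lemma}[Splitting at intermediate scales]\label{3.split}
In Theorem \ref{2.limit}, suppose that $F_i(z_i)=1$ and $\abs{t_i}\ll r_i\ll1$. Then $X=Y\times\RR$ is smooth, and $Y$ is one of
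\[
\RR^3,\qquad S^2\times\RR,\qquad S^2\times_{\ZZ_2}\RR,\qquad S^3/\Gamma.
\]
The functions $u_i=(F_i-1)/r_i$ subconverge locally smoothly to a time-independent unit speed coordinate $u$ on the last factor, and the Gaussian factor of $v_X$ in this direction is centered at $u=0$.
\end{lemma}

\begin{proof}
Put $\eps_i(s)=\abs{t_i+r_i^2s}/r_i$, which tends to zero locally uniformly. With respect to the rescaled flows $\tilde g_i(s)$, the identities (\ref{2.F}) become
\begin{equation}\label{3.u}
\abs{\D u_i}^2=1+r_iu_i-\eps_i^2R,\qquad \D^2u_i=\tfrac{r_i}{2}\tilde g_i-\eps_i\Rc,\qquad \partial_su_i=-\eps_iR.
\end{equation}
Lemma \ref{2.moment} gives, in rescaled time,
\begin{equation}\label{3.mom}
\int(u_i-2r_i\abs s)^2\,d\nu_{z_i;s}\leq2\abs s(1+2r_i^2\abs s).
\end{equation}
Since $v_X>0$, the $u_i(\cdot,-1)$ are therefore bounded at some points of a fixed compact subset of $X_{\mathrm{reg}}$. As $X_{\mathrm{reg}}$ is connected, (\ref{3.u}) shows that the $u_i$ subconverge locally smoothly to a function $u$ with $\abs{\D u}=1$, $\D^2u=0$ and $\partial_su=0$.

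In an orbifold chart, the parallel field $\D u$ extends over the origin and gives a unit vector fixed by the local group. At an isolated singularity this group is nontrivial and acts freely on $S^3$. Hence $X$ has no singularities, and it splits as $Y\times\RR$ with $Y$ a three-dimensional shrinker. Every compact domain in $X$ embeds into some $M_i$, so $Y$ is orientable. This excludes $\RR P^2\times\RR$, and the list follows from the classification in dimension three \cite{CCZ08}.

Finally, $u$ is Gaussian with variance $2\abs s$ under $v_XdV_s$, while (\ref{3.mom}) and Fatou's lemma give $\int u^2v_X\,dV_s\leq2\abs s$. Thus its mean is zero.
\end{proof}

The next lemma is the key step. Note that the entropy drop is assumed to be small at only one of the two points.

\begin{lemma}[Separation forces an entropy drop]\label{3.annulus}
There is $\delta\in(0,1)$ with the following property. Let $x,y\in\sB\cap\{f\geq1\}$ and $r=D(\hat x,\hat y)$. If $(\delta f(x))^{-1}\leq r\leq\delta$, then
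\[
\sN_{\hat x}(\delta r^2)-\sN_{\hat x}(r^2/\delta)>\delta.
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $x_i,y_i,r_i$ with $\delta_i\to0$. We pass to subsequences without further mention. By (K3), $(\hat x_i,r_i)$ is almost self-similar. Shift and rescale the flows so that $\hat x_i$ lies at time $0$ and $D(\hat x_i,\hat y_i)=1$. Then $\hat y_i$ lies at a time $a_i\to a\in[-1,1]$. We have $1/f_i(x_i)\leq\delta_ir_i$ and $1/f_i(y_i)\leq1/f_i(x_i)+r_i^2\leq2\delta_ir_i$. So the definition of $\sB$, (\ref{2.hat}) and (K3) give, after rescaling,
\begin{equation}\label{3.low}
\sN_{\hat x_i}(\tau)\leq\log\tfrac23,\qquad \sN_{\hat y_i}(\tau)\leq\log\tfrac23\qquad\text{for }\tau\geq4\delta_i^2.
\end{equation}
Lemma \ref{3.split} applies. Since $\mu_\infty\leq\log\frac23<\log\frac2e$, the limit is $X=Y\times\RR$ with $Y=S^3/\Gamma$ or $Y=S^2\times_{\ZZ_2}\RR$. We will show that $a=0$ and that the kernels based at $\hat y_i$ also converge to $v_X$.

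\medskip
Step 1 (The second kernel): Let $v_i=K(\hat y_i;\cdot,\cdot)$. By (K1) and interior parabolic estimates, the $v_i$ converge locally smoothly on $X\times(-\infty,\min\{a,0\})$ to a solution $v\geq0$ of the conjugate heat equation with mass at most one. This mass is constant in time. Indeed, a cutoff function $\eta$ at scale $L$ depending only on the Euclidean variables satisfies $\frac{d}{ds}\int\eta v\,dV_s=-\int v\Delta\eta\,dV_s=O(L^{-2})$.

Fix $o\in X$, and at a given time $s$ let $o_i\in M_i$ be its image. Since $X$ is smooth and complete, balls of fixed radius around $o_i$ eventually lie in the image of a fixed compact set. One such ball carries half of $\nu_{\hat x_i;s}$, so by the variance bound these measures have bounded second moments about $o_i$. The number $2$ is admissible for $\hat x_i,\hat y_i$, so their measures have Wasserstein distance at most $2$ at $s=-5$. Hence the $\nu_{\hat y_i;-5}$ have bounded first moments and lose no mass in the limit. Thus $v$ has mass one at all times. By the variance bound again, the $\nu_{\hat y_i;s}$ then have bounded second moments about $o_i$ for each $s<\min\{a,0\}$.

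With $\tau=a-s$, we obtain
\begin{equation}\label{3.v}
v\leq e^{-\umu}(4\pi\tau)^{-2},\qquad \iint d_s^2\,(v\,dV_s)\otimes(v\,dV_s)\leq H\tau,\qquad \int u^2v\,dV_s\leq2\tau,
\end{equation}
and
\begin{equation}\label{3.vent}
\sN_v(\tau):=-\int v\log\big((4\pi\tau)^2v\big)dV_s-2\leq\log\tfrac23.
\end{equation}
Here (\ref{3.v}) follows from (K1), (K2), Lemma \ref{2.moment} at $\hat y_i$, and Fatou's lemma. For (\ref{3.vent}), apply Fatou's lemma to the nonnegative functions $-v_i\log(e^{\umu}(4\pi(a_i-s))^2v_i)$, and use (\ref{3.low}) and the fact that all masses equal one.

\medskip
Step 2 (The times agree): Suppose that $a>0$. By (\ref{3.v}), as $s\nearrow0$ the function $v$ stays bounded, and half of its mass lies in a ball of bounded radius. This is impossible, because the spherical factor collapses and the volumes of such balls tend to zero uniformly. Hence $a\leq0$.

Let $K_X$ be the heat kernel of $(X,h_s)$. It is a finite sum, over deck transformations, of products of a spherical and a Euclidean kernel. By uniqueness of bounded solutions, for $s<s'<a$ we have
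\[
v(\xi,s)=\int_XK_X(\cdot,s';\xi,s)\,v(\cdot,s')\,dV_{s'}.
\]
The Lipschitz constant of $K_X(\cdot,s';\xi,s)$ with respect to $h_{s'}$ is nonincreasing in $s'$. By (\ref{3.v}) there are points $\xi_{s'}$ with $\int d_{s'}^2(\xi_{s'},\cdot)v\,dV_{s'}\leq H(a-s')$, and therefore
\begin{equation}\label{3.rep}
v(\xi,s)=\lim_{s'\nearrow a}K_X(\xi_{s'},s';\xi,s).
\end{equation}
The Euclidean components of $\xi_{s'}$ stay bounded, since otherwise $v\equiv0$. So $\xi_{s'}\to\xi_*$ along a sequence, and the last inequality in (\ref{3.v}) gives $u(\xi_*)=0$. If $a<0$, then $v$ is the conjugate heat kernel based at the smooth point $(\xi_*,a)$. In that case $\sN_v(\tau)\to0$ as $\tau\to0$, contradicting (\ref{3.vent}). Hence $a=0$.

\medskip
Step 3 (The kernels agree): The heat equation on a shrinking sphere is the standard one in a time variable proportional to $-\log\abs{s'}$. So the spherical kernel in (\ref{3.rep}) converges to a constant. If $Y=S^3/\Gamma$, this gives $v=v_X$. If $Y=S^2\times_{\ZZ_2}\RR$, then, since the sphere has area $8\pi\tau$,
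\[
v=\frac{1}{2(4\pi\tau)^2}\,e^{-u^2/4\tau}\Big(e^{-(w-w_*)^2/4\tau}+e^{-(w+w_*)^2/4\tau}\Big),
\]
where $\pm w_*$ is the $w$-coordinate of $\xi_*$. If $w_*\neq0$, the two Gaussians separate as $\tau\to0$, and $\sN_v(\tau)\to\log2-1>\log\frac23$. This contradicts (\ref{3.vent}). Hence $w_*=0$, and again $v=v_X$.

Thus the two sequences of kernels have the same limit. Since their second moments are bounded, their Wasserstein distance at $s=-\frac18$ tends to zero. As $a_i\to0$, the number $\frac12$ is admissible for large $i$ by (K2). This contradicts $D(\hat x_i,\hat y_i)=1$.
\end{proof}

\begin{prop}[Covering the set of low entropy]\label{3.cover}
There is a set $P\subset\sB$ of at most $C$ points such that $\sB\subset\bigcup_{x\in P}B_{\ell(x)}(x)$.
\end{prop}

\begin{proof}
Call a set \emph{separated} if any two of its points satisfy $d(x,y)\geq\min\{\ell(x),\ell(y)\}$. It suffices to bound the size of every finite separated set $P\subset\sB$, since a maximal one then gives the covering. By (\ref{2.ell}) and (\ref{2.vol}),
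\begin{equation}\label{3.pack}
\#\big(P\cap B_{L\ell(x)}(x)\big)\leq C(L)\qquad\text{for all }x\in M.
\end{equation}
Let $\delta$ be as in Lemma \ref{3.annulus}. Applying (\ref{3.pack}) at $p$, we may discard boundedly many points and assume that $f\geq8\delta^{-2}$ on $P$. Then Lemma \ref{2.compare} and (\ref{3.pack}) give
\begin{equation}\label{3.near}
\#\big\{y\in P:\ D(\hat x,\hat y)\leq(\delta f(x))^{-1}\big\}\leq C\qquad\text{for all }x\in P.
\end{equation}

Equip $P$ with the pseudometric $D(\hat x,\hat y)$ and put $P_0=P$. If $P_j$ has diameter $d_j>0$, Lemma \ref{2.doubling} provides $P_{j+1}\subset P_j$ with diameter at most $d_j/8$ and $\#P_{j+1}\geq\#P_j/m$. The process stops at a set $P_k$ of diameter zero, and (\ref{3.near}) gives $\#P\leq Cm^k$. It remains to bound $k$.

Fix $x\in P_k$. For each $j<k$ choose $y_j\in P_j$ with $r_j:=D(\hat x,\hat y_j)\in[d_j/2,d_j]$. Then $r_{j+1}\leq r_j/4$, and $r_0\leq100$ by Lemma \ref{2.compare}. So boundedly many $r_j$ exceed $\delta$, and by (\ref{3.near}) boundedly many are less than $(\delta f(x))^{-1}$. For each remaining $j$, Lemma \ref{3.annulus} says that $\sN_{\hat x}$ drops by more than $\delta$ on $[\delta r_j^2,r_j^2/\delta]$. No number lies in more than $1+\log_{16}\delta^{-2}$ of these intervals, and the total drop is at most $\abs{\umu}$ by (K3). Hence $k\leq C$.
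\end{proof}

\section{Proof of the curvature estimate and of compactness}\label{S4}

We first check that all bubbles lie in $\sB$.

\begin{lemma}[Large curvature implies low entropy]\label{4.bubble}
We have $\abs{\Rm}\leq C\ell^{-2}$ on $M\setminus\sB$.
\end{lemma}

\begin{proof}
Otherwise there are shrinkers $M_i$ and points $x_i\notin\sB$ with $\abs{\Rm}(x_i)^{-1/2}\ll\ell(x_i)$. By (O1) we find almost self-similar scales $r_i$ at $(x_i,-1)$ with $\abs{\Rm}(x_i)^{-1/2}\ll r_i\ll\ell(x_i)$. By (K3) and (K4), $\log\frac23\leq\mu_\infty\leq-\eps_0$. On the other hand, $r_i^2R(x_i)\to0$ by (\ref{2.ell}), so (O2) gives $\mu_\infty=-\log\abs\Gamma$. This is impossible for an integer $\abs\Gamma$.
\end{proof}

Above the scale $\ell$, the splitting rules out orbifold points, and the scalar curvature alone controls the geometry.

\begin{lemma}[Small scalar curvature implies regularity]\label{4.large}
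There is $L\in[1,\infty)$ such that the following holds on every orientable shrinker. If $L\ell(x)\leq r\leq22/\ell(x)$ and $R(x)\leq r^{-2}$, then $\sN_x(r^2/L^2)\geq-\eps_0$.
\end{lemma}

\begin{proof}
Consider counterexamples $x_i,r_i$ with $L_i\to\infty$. Then $f_i(x_i)\to\infty$. By (O1) there are almost self-similar scales $\varrho_i$ at $(x_i,-1)$ with $r_i/L_i\ll\varrho_i\ll r_i$, and $\mu_\infty\leq-\eps_0$ by (K3). Put $\hat\varrho_i=\varrho_if_i(x_i)^{-1/2}$. By (\ref{2.hat}), the sequence $(\hat x_i,\hat\varrho_i)$ is almost self-similar with the same $\mu_\infty$, and
\[
1/f_i(x_i)\ll\hat\varrho_i\ll1,\qquad \hat\varrho_i^2R(\hat x_i)=\varrho_i^2R(x_i)\to0.
\]
The limit is smooth by Lemma \ref{3.split} and a flat cone by (O2). So it is $\RR^4$ and $\mu_\infty=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.main2}]
If $M$ is not orientable, its orientation cover is a shrinker with entropy $\mu(g)+\log2$. The projection does not increase distances, so the estimate on the cover implies the estimate on $M$, with $Q$ replaced by its image. We may thus assume that $M$ is orientable.

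Take $P$ from Proposition \ref{3.cover} and $Q_x$ from Lemma \ref{2.local}, and set $Q=\{p\}\cup\bigcup_{x\in P}Q_x$. Then $\#Q\leq N(\umu)$. Lemma \ref{2.local}(b) and Lemma \ref{4.bubble} give
\begin{equation}\label{4.crude}
\abs{\Rm}\leq C\big(\ell^{-2}+d(\cdot,Q)^{-2}\big)\qquad\text{on }M\setminus Q.
\end{equation}
Let $x\notin Q$ and $r=\min\{R(x)^{-1/2},d(x,Q)\}$. We have to show that $\abs{\D^k\Rm}(x)\leq C(k)r^{-2-k}$. Since $p\in Q$, (\ref{2.ell}) gives $r\leq22/\ell(x)$. Let $L$ be as in Lemma \ref{4.large}. If $r\geq L\ell(x)$, the claim follows from that lemma and (K4). If $r<L\ell(x)$, then (\ref{4.crude}) gives $\abs{\Rm}\leq Cr^{-2}$ on $B_{r/2L}(x)$, and the claim follows from Lemma \ref{2.local}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.main1}]
By Lemma \ref{2.local}(a) and (\ref{2.vol}), the energies of the balls $B_r(p_i)$ are bounded in terms of $r$. So \cite[Thm.~1.1]{HM11} gives a subsequence converging to an orbifold shrinker. Let $Q_i\subset M_i$ be the sets from Theorem \ref{1.main2}. After labeling their points and passing to a further subsequence, each of these points either converges in $M_\infty$ or escapes to infinity. Let $S$ be the set of limits, so that $\#S\leq N$.

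By (\ref{1.est}) and $R\leq f$, the curvatures of $g_i$ and all their derivatives are uniformly bounded near each point of $M_\infty\setminus S$. Together with (\ref{2.vol}) and the soliton equation, this shows that the limit and the convergence are smooth there. Finally, $\ell(q_i)$ has a positive limit for each $q\in S$, so Lemma \ref{2.local}(a) bounds each summand in (\ref{1.count}) by $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{1.cor}]
If $M$ is flat, there is nothing to prove. Otherwise $R>0$, and the estimate holds on every compact set. If $M$ is noncompact, Chow-Lu-Yang \cite{CLY11} proved that $R\geq c\,d(\cdot,p)^{-2}$ outside a compact set, with $c>0$ depending on the shrinker. Since $Q$ is finite, we also have $d(\cdot,Q)\geq\frac12d(\cdot,p)$ outside a compact set. The estimate now follows from (\ref{1.est}), and the quadratic growth from $R\leq f$.
\end{proof}

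\appendix
\section{Proofs of the auxiliary lemmas}\label{SA}

\begin{proof}[Proof of Lemma \ref{2.local}]
(a) We use the conformal change of \cite{LLW21}. The metric $\bar g=\ell^{-2}e^{f(x)-f}g$, with the constant $\ell=\ell(x)$, has Ricci tensor
\[
\Rc_{\bar g}=\tfrac12\big(df\otimes df+(3-f)g\big).
\]
By (\ref{2.ell}) and (\ref{2.vol}), on $B_{4\ell}(x)$ it is uniformly equivalent to $\ell^{-2}g$, has bounded Ricci curvature, and is noncollapsed. In dimension four, a two-sided Ricci bound and a lower volume bound on a relatively compact ball give an interior $L^2$ bound for the curvature \cite{CN15}. The Weyl energy is conformally invariant, so a covering argument bounds the Weyl energy of $g$ on $B_{2\ell}(x)$.

For the Ricci part we localize an argument of Munteanu-Sesum \cite{MS13}. Let $\eta$ be a cutoff function supported in $B_{4\ell}(x)$, equal to $1$ on $B_{2\ell}(x)$, with $\abs{\D\eta}\leq1/\ell$. The soliton equation and $\operatorname{div}(e^{-f}\Rc)=0$ give
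\[
\int\eta^2\abs{\Rc}^2e^{-f}dV=\int\big(\tfrac12\eta^2R+2\eta\Rc(\D\eta,\D f)\big)e^{-f}dV.
\]
After absorption, the left side is at most $\int(\eta^2R+4\abs{\D\eta}^2\abs{\D f}^2)e^{-f}dV\leq Ce^{-f(x)}$. This proves (a).

(b) We have the Sobolev inequality $\|\varphi\|_{L^4}^2\leq C\int(\abs{\D\varphi}^2+R\varphi^2)dV$ from \cite[Thm.~1]{LW20}, and the equation
\begin{equation}\label{A.Rm}
\Delta\Rm=\D_{\D f}\Rm+\Rm+\Rm*\Rm.
\end{equation}
For $y\in B_\ell(x)$ and $r\leq\ell$, the quantities $r\abs{\D f}$ and $r^2R$ are bounded on $B_r(y)$. Moser iteration, as in \cite[Lemma~3.3]{HM11}, therefore yields $\eps>0$ such that $\int_{B_r(y)}\abs{\Rm}^2dV\leq\eps$ implies $\abs{\Rm}(y)\leq Cr^{-2}$. Let $r(y)$ be the largest $r\leq\ell$ satisfying this energy bound. By smoothness, $r(y)$ has a positive infimum on $B_\ell(x)$.

Among the balls $B_{r(y)}(y)$ with $r(y)<\ell$, successively select one that is disjoint from those already selected and whose radius is at most twice the infimum of the available radii. Each selected ball has energy $\eps$, so by (a) the process stops after at most $C/\eps$ steps. Let $Q_x$ consist of $x$ and the selected centers. If $r(y)<\ell$, the first selected ball $B_{r(q)}(q)$ meeting $B_{r(y)}(y)$ has $r(q)\leq2r(y)$. Hence $d(y,Q_x)\leq3r(y)$, and (b) follows.

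(c) After rescaling $r$ to one, $\abs{\D f}$ and $\abs{\Rm}$ are bounded. The claim is then the standard interior estimate for (\ref{A.Rm}), in which the higher derivatives of $f$ are replaced by curvature terms using the soliton equation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{2.moment}]
Let $s=t-\tau$. For times $\sigma\in[s,t]$, put $U=F-1-2(t-\sigma)$ and $V=F+2(\sigma-s)$. Both solve the heat equation, and $\abs{\D U}^2\leq F\leq V$ by (\ref{2.F}). So $G=U^2+2(\sigma-s)V\geq0$ satisfies $\Box G=2V-2\abs{\D U}^2\geq0$. Since $G(z)=2\tau(1+2\tau)$, the claim is (\ref{2.super}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{2.doubling}]
Let $r_1$ be admissible for $z_1,z_2$ and $r_2$ for $z_2,z_3$. The time $\min\{t_1,t_3\}-(r_1+r_2)^2$ precedes both $\min\{t_1,t_2\}-r_1^2$ and $\min\{t_2,t_3\}-r_2^2$. By (K2), $r_1+r_2$ is admissible for $z_1,z_3$. This proves the triangle inequality.

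For the covering we adapt Bamler's volume argument \cite{Bam20a}. After rescaling, it suffices to bound the number of points $z_j$ with $D(z_j,z_0)\leq1$ and pairwise distances greater than $\frac1{16}$. Define $\sigma$ by $6\sqrt{2H}\sigma=\frac1{16}$. Since $\abs{t_j-t_0}\leq1$, we may split the points into boundedly many groups and assume that all $t_j$ lie in one interval $[s+\sigma^2,s+2\sigma^2]$.

Let $B_j$ be the $g_s$-ball of radius $2\sqrt{2H}\sigma$ around a center of $\nu_{z_j;s}$, so that $\nu_{z_j;s}(B_j)\geq\frac34$. If two of these balls met, the corresponding measures would have Wasserstein distance at most $6\sqrt{2H}\sigma$, and $\frac1{16}$ would be admissible. So the $B_j$ are disjoint.

At time $s_0=t_0-5$, each $\nu_{z_j;s_0}$ is within Wasserstein distance $2$ of $\nu_{z_0;s_0}$. Hence there is a $g_{s_0}$-ball $B$ of radius $4(2+\sqrt{5H})$ with $\nu_{z_j;s_0}(B)\geq\frac34$ for all $j$. Put $\chi(y)=\nu_{(y,s);s_0}(B)\in[0,1]$. The semigroup property gives $\int\chi\,d\nu_{z_j;s}\geq\frac34$, and so $\int_{B_j}\chi\,d\nu_{z_j;s}\geq\frac12$. The upper bound for $K$ then gives $\int_{B_j}\chi\,dV_s\geq c$. On the other hand, $\int_M\chi\,dV_s\leq\Vol_{s_0}B\leq C$ by (K1) and (\ref{2.vol}). This bounds the number of points.
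\end{proof}

\begin{proof}[Proof of Lemma \ref{2.compare}]
Lemma \ref{2.moment} with $\tau\leq2$ gives $\int F\,d\nu_{\hat x;-2}\leq10$. At time $-2$, the growth estimate for $f$ gives $d_{-2}(p,\cdot)\leq2\sqrt F+20\sqrt2$. So $\nu_{\hat x;-2}$ and $\nu_{\hat y;-2}$ are both within Wasserstein distance $50$ of the Dirac measure at $p$, and $100$ is admissible.

For the second claim, let $d=d(x,\cdot)$ and $\Delta_f=\Delta-\D_{\D f}$. Along a minimizing geodesic of length $d$ starting at $x$ we have $\abs{\D f}\leq\sqrt{f(x)}+d/2$. The Laplacian comparison of Wei-Wylie \cite[Thm.~1.1]{WW09} thus gives $\Delta_fd\leq3/d+\sqrt{f(x)}+d/2$ weakly. Hence $\psi=\ell(x)^2+d^2$ satisfies
\[
\Delta_f\psi\leq8+2\sqrt{f(x)}\,d+d^2\leq9+\ell(x)^{-2}d^2\leq\Lambda\psi,\qquad\Lambda=18f(x).
\]
Since $\Box(\psi\circ\phi_\sigma)=-\abs\sigma^{-1}(\Delta_f\psi)\circ\phi_\sigma$, the function $\abs\sigma^{-\Lambda}\psi\circ\phi_\sigma$ is a supersolution of the heat equation. For $s<t=-1/f(x)$, inequality (\ref{2.super}) yields
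\begin{equation}\label{A.drift}
\int d\big(x,\phi_s(\cdot)\big)^2d\nu_{\hat x;s}\leq(s/t)^\Lambda\ell(x)^2\leq e^{18(t-s)/t^2}\abs t.
\end{equation}
The same holds for $y$ and $t'=-1/f(y)$.

Now $r=2A\abs t$ is admissible and $\abs{t-t'}\leq r^2\leq\abs t/2$. At $s=\min\{t,t'\}-r^2$, both $t-s$ and $t'-s$ are at most $8A^2t^2$. So the right side of (\ref{A.drift}) is at most $C(A)\abs t$ for both points. The images of the two measures under $\phi_s$ have Wasserstein distance at most $r/\sqrt{\abs s}\leq2A\sqrt{\abs t}$ with respect to $g$. The triangle inequality gives $d(x,y)\leq C(A)\sqrt{\abs t}$, and $\abs t\leq2\ell(x)^2$ completes the proof.
\end{proof}

\end{document}
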